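# On character and altitude of Boolean algebras

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Starting from $\square_{\omega_1}$, we obtain by ccc forcing an infinite Boolean algebra such that every nonprincipal ultrafilter on every homomorphic image has character $\aleph_2$. Its Stone space is countably tight and contains no nontrivial convergent sequence of length $\omega$ or $\omega_1$. This settles questions of Hušek and Juhász and shows that the altitude of a Boolean algebra can exceed $\aleph_1$.

## Introduction

Shelah and Spinas [ShSp] showed that character, among other cardinal functions, can drop in an ultraproduct of Boolean algebras. Their argument rests on controlling which cardinals occur as characters of ultrafilters. Here we take up the most basic problem of that kind: must a small cardinal always occur?

Let $B$ be an infinite Boolean algebra. Its *pseudo-altitude* $pa(B)$ is the least character of a nonprincipal ultrafilter on a homomorphic image of $B$. Its *altitude* $alt(B)$ is the least regular $\kappa$ such that some ultrafilter on $B$ is the union of a strictly increasing $\kappa$-sequence of filters. Since the closure of a countable subset of the Stone space has weight at most $2^{\aleph_0}$, we have
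$$alt(B)\le pa(B)\le 2^{\aleph_0}.$$
It is an old problem whether these functions are bounded by $\aleph_1$ (see [DMR], [K1]). Its topological form goes back to Hušek [H] and Juhász (see [DH]):

*Does every infinite compact Hausdorff space contain a nontrivial convergent sequence of length $\omega$ or $\omega_1$?*

Juhász [J] also asked whether every countably tight compact space has a point of character at most $\aleph_1$. We show that all these questions consistently have a negative answer (Theorem 3.4 and Corollary 4.2). No large cardinals are needed.

Positive answers hold under CH. Koszmider [K1] showed that $pa\le\aleph_1$ is also consistent with the failure of CH. Dow and Hart [DH] answered the topological question positively in the Cohen and random models, and after iterating property K forcings over a model of CH. In the other direction, each of the two lengths was known to be avoidable separately. Fedorchuk [F] used $\diamondsuit$ to build an infinite, countably tight compact space without convergent $\omega$-sequences. Juhász, Koszmider and Soukup [JKS] forced a compact space which is not first countable and has no convergent $\omega_1$-sequences. We know of no earlier example avoiding both.

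Our space is a Fedorchuk resolution of length $\omega_2$, organized along a tree as in [K2]. Along a single branch it resembles the spaces of [BSh], [R] and [JKS]. Those are forced in one step, whereas we must also resolve the points added by the forcing. We therefore iterate, and the main task is to retain the ccc at nodes of cofinality $\omega_1$. As in Jensen's construction of an $\aleph_2$-Souslin tree, a square sequence guides us through these nodes. The conditions resemble the dual Mathias conditions of Carlson and Simpson, and antichains are sealed in the manner of Shelah's oracle chain condition.

The spaces are described in §1 and the forcing in §2. The chain condition is proved in §3. In §4 we draw the conclusions for cardinal functions, using the following theorem from [JSz].

**Fact.** *Every compact Hausdorff space of uncountable tightness contains a nontrivial convergent $\omega_1$-sequence.*

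A sequence *converges nontrivially* to $x$ if its terms differ from $x$ and every neighbourhood of $x$ contains a final segment of it. A set $b$ *splits* $c$ if $c\cap b$ and $c\setminus b$ are both nonempty. A *ring* is a family of sets closed under finite unions and differences. The letter $U$ always denotes a clopen subset of $2^\omega$.

## 1. Resolutions

A *node* is a function $t:\beta\to2^\omega$ with $\beta=\ell(t)<\omega_2$. For a node $t$, and also for $t:\omega_2\to 2^\omega$, put
$$X_t=\{(\gamma,y):\gamma<\ell(t),\ y\in 2^\omega,\ y\ne t(\gamma)\}.$$

**Definition 1.1.** A *resolution system* assigns to every node $t$ a continuous map $\pi_t:X_t\to2^\omega$. Here $X_t$ carries a locally compact, zero-dimensional Hausdorff topology, with ring of compact open sets $R_t$, defined recursively as follows.

Given $X_t$ and $\pi_t$, with $\ell(t)=\beta$, let
$$Z_t=X_t\cup(\{\beta\}\times2^\omega),\qquad \hat U=\pi_t^{-1}[U]\cup(\{\beta\}\times U).$$
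Identify $Z_t$ with the closed subspace $\mathrm{graph}(\pi_t)\cup(\{\infty\}\times2^\omega)$ of $(X_t\cup\{\infty\})\times2^\omega$, where $X_t\cup\{\infty\}$ is the one-point compactification. Thus $Z_t$ is compact, and its clopen sets are the sets $\hat U\mathbin\triangle a$ with $a\in R_t$. Give
$$X_{t^\frown r}=Z_t\setminus\{(\beta,r)\}$$
the subspace topology, so that $R_{t^\frown r}=\{\hat U\mathbin\triangle a:r\notin U,\ a\in R_t\}$. At limit lengths, including $\omega_2$, take the union of the earlier spaces, each being open in it.

A subset of $X_t$ is *unbounded* if no member of $R_t$ contains it. Note that $|R_t|\le\aleph_1$ for every node $t$.

These spaces acquire new points in forcing extensions, but this is harmless. The map $\pi_t$ is coded by the operation $(a,U)\mapsto a\cap\pi_t^{-1}[U]$ on $R_t$, and a member of $R_{t^\frown r}$ is coded by a pair $(U,a)$. By induction, the ring $R_t$ does not depend on the model, and in each model $X_t$ is its Stone space. We identify members of $R_t$ with their codes. Boolean relations between them, and membership of a given point, are absolute.

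Given a resolution system, let $Y$ be the set of all $x:\omega_2\to2^\omega$. For a node $t$ define $f_t:Y\to Z_t$ by $f_t(z)=(\gamma,z(\gamma))$, where $\gamma$ is least with $z(\gamma)\ne t(\gamma)$, or $\gamma=\ell(t)$ if $t\subset z$. Give $Y$ the coarsest topology making all $f_t$ continuous. For $x\in Y$ define $e_x:Y\setminus\{x\}\to X_x$ in the same way, by the first place of disagreement with $x$.

**Lemma 1.2.** *$Y$ is a compact zero-dimensional Hausdorff space. The sets $Y\setminus e_x^{-1}[a]$, for $a\in R_x$, form a neighbourhood base at $x$.*

*Proof:* If $a\in R_{x\restriction\beta}$, then $e_x^{-1}[a]=f_{x\restriction\beta}^{-1}[a]$ is clopen and misses $x$. These sets cover $Y\setminus\{x\}$, so $Y$ is Hausdorff.

Let $t$ be a node and $O$ a neighbourhood of $f_t(x)$ in $Z_t$. Let $s$ be the longest common initial segment of $t$ and $x$, and let $\gamma=\ell(s)$. Then $f_t(x)=f_s(x)=(\gamma,x(\gamma))$. Choose a clopen $O'\subseteq Z_s$ with $f_s(x)\in O'\subseteq O$, omitting $(\gamma,t(\gamma))$ if $s\ne t$. Put $a=Z_s\setminus O'\in R_{x\restriction(\gamma+1)}$. If $z\notin e_x^{-1}[a]$, then $f_s(z)\in O'$, and so $f_t(z)=f_s(z)\in O$. This proves the second assertion.

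Let $\mathcal U$ be an ultrafilter on the set $Y$. Define $x$ recursively so that the image of $\mathcal U$ under $f_{x\restriction\beta}$ converges to $(\beta,x(\beta))$. This is possible because $Z_{x\restriction\beta}$ is compact and, by the earlier choices, no $f_{x\restriction\beta}^{-1}[a]$ with $a\in R_{x\restriction\beta}$ belongs to $\mathcal U$. Then $\mathcal U$ converges to $x$. $\square$

## 2. The iteration

Fix a $\square_{\omega_1}$-sequence $\langle C_\beta\rangle$. For limit $\beta<\omega_2$ let $E_\beta$ be the set of limit points of $C_\beta$ below $\beta$, and let $E_\beta=\emptyset$ otherwise. Every $\gamma\in E_\beta$ has cofinality $\omega$ and satisfies $E_\gamma=E_\beta\cap\gamma$. The set $E_\beta$ is empty, has a maximum, or is cofinal in $\beta$. If $cf(\beta)=\omega_1$, it is a club of order type $\omega_1$. We write $E_t$ for $E_{\ell(t)}$.

We define a finite support iteration $\langle\mathbb P_\alpha:\alpha\le\omega_2\rangle$ with generic filters $G_\alpha$. At stage $\alpha$ we *treat* every node $t\in V[G_\alpha]$ which has not yet been treated, but all of whose proper initial segments have been. We then write $st(t)=\alpha$. For each such $t$ we define in $V[G_\alpha]$ a poset $\mathbb T_t$ adding $\pi_t$. The iterand $\mathbb T_\alpha$ is the finite support product of these posets. In §3 we prove inductively that $\mathbb P_\alpha$ is ccc, so we may assume this while describing stage $\alpha$.

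The empty node needs no forcing. A node is *large* if its length has cofinality $\omega_1$. The other nonempty nodes are *small*. For small $t$ we also produce a partition $P_t=\{K^t_i:i<\omega\}$ of $X_t$ into nonempty members of $R_t$.

Write $P\le P'$ if every member of $P$ is contained in a member of $P'$, and $P\le^*P'$ if this holds with finitely many exceptions. When $t$ is fixed, we abbreviate $P_{t\restriction\gamma},X_{t\restriction\gamma},R_{t\restriction\gamma}$ to $P_\gamma,X_\gamma,R_\gamma$. Let $\mathcal A_t$ be the ring generated by $\bigcup_{\gamma\in E_t}P_\gamma$.

**Definition 2.1.** A nonempty node $t$ is *correctly treated* if the following hold.

(a) If $s\subsetneq t$ is small, then each set $\pi_t^{-1}[U]$ splits only finitely many members of $P_s$.

(b) If $t$ is small, then $P_s\le^*P_t$ for all small $s\subsetneq t$. Moreover $\pi_t$ is constant on each member of $P_t$, with different values on different members.

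(c) Let $t$ be small. If $E_t$ is cofinal in $\ell(t)$, then $P_t\subseteq\mathcal A_t$. If $E_t$ has a maximum $\gamma$, then $P_\gamma\le P_t$.

(d) If $F\in V[G_{st(t)}]$ is an unbounded subset of $X_t$, then $\pi_t[F]$ is dense in $2^\omega$.

For the rest of this section fix $t$, assume that its nonempty proper initial segments were correctly treated, and work in $V[G_{st(t)}]$.

**Lemma 2.2.**

*(1) If $s\subsetneq t$ is small, each member of $R_t$ splits only finitely many members of $P_s$.*

*(2) Let $P\subseteq R_t$ be a partition of $X_t$, and let $s\subseteq u\subsetneq t$ with $s,u$ small. If $P_u\le^*P$, then $P_s\le^*P$.*

*(3) If $\gamma\in E_t$, then $\mathcal A_t\cap R_\gamma$ is contained in the countable ring generated by the $P_{\gamma'}$ with $\gamma'\in E_t$, $\gamma'\le\gamma$.*

*(4) For $\gamma<\ell(t)$, the set $F_\gamma=\{(\gamma,y):y\text{ eventually zero},\ y\ne t(\gamma)\}$ is unbounded in $X_t$.*

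*Proof:* (1) The ring $R_t$ is generated by sets $\hat U$ formed at proper initial segments of $t$. Those formed before $s$ meet only finitely many members of $P_s$. Those formed at $s$ split none, and (a) applies to the later ones.

(2) Finitely many members of $P$ cover the exceptional members of $P_u$. By (1), they split only finitely many members of $P_s$. Now use $P_s\le^*P_u$.

(3) Call that ring $\mathcal B$ and fix $K\in P_\gamma$. We show by induction on $\gamma'\in E_t$ that $K\cap K'\in\mathcal B$ for all $K'\in P_{\gamma'}$. We may assume $\gamma'>\gamma$. If $E_{\gamma'}$ is cofinal in $\gamma'$, then by (c), $K'$ is a Boolean combination of members of earlier partitions. Otherwise $E_{\gamma'}$ has a maximum $\bar\gamma\ge\gamma$. Finitely many members of $P_{\bar\gamma}$ cover $K$, and by (c), $K'$ splits none of them. In both cases the induction hypothesis applies. Thus $a\cap K\in\mathcal B$ for all $a\in\mathcal A_t$. If $a\in R_\gamma$, finitely many such $K$ cover $a$.

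(4) Use induction on $\ell(t)$. The case $\ell(t)=\gamma+1$ and the limit case are clear. Let $t=s^\frown r$ with $\ell(s)>\gamma$. Each member of $R_t$ is contained in some $\hat U\cup a$ with $r\notin U$ and $a\in R_s$. The set $F_\gamma\setminus a$ is unbounded in $X_s$ and belongs to $V[G_{st(s)}]$. By (d), its image under $\pi_s$ is not contained in $U$. $\square$

**Definition 2.3.** Suppose $E_t$ is cofinal in $\ell(t)$. A *frame* is a tuple
$$p=(a_0,\dots,a_{m-1};\gamma),$$
where $\gamma\in E_t$ and the $a_i$ are pairwise disjoint members of $\mathcal A_t$ whose union is a finite union of members of $P_\gamma$. We call $\gamma$ the *level*, the $a_i$ the *parts*, and their union $\mathrm{supp}(p)$ the *support*. The *blocks* of $p$ are its parts together with the members of $P_\gamma$ disjoint from its support. A frame $p'$ *coarsens* $p$ if its level is at least $\gamma$ and each block of $p$ is contained in a block of $p'$.

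(1) $Q_t$ consists of the frames with two parts. Put $p'\le p$ if $p'$ coarsens $p$ and $a_i\subseteq a_i'$ for $i<2$.

(2) $S_t$ consists of the frames with nonempty parts. Put $p'\le p$ if $p'$ coarsens $p$ and its sequence of parts end-extends that of $p$.

We adjoin a weakest element to each poset. Note that $|Q_t|\le\aleph_1$.

**Lemma 2.4.** *Let $p$ be a condition of level $\gamma$ in $Q_t$ or $S_t$. Let $\gamma\le\gamma'\in E_t$ and $b\in R_{\gamma'}$. Then $p$ has an extension of level $\gamma'$ whose support is strictly larger and contains $b$. In $Q_t$, all the new support can be put into either prescribed part.*

*Proof:* Take a finite union $w$ of members of $P_{\gamma'}$ which properly contains $\mathrm{supp}(p)$, contains $b$, and contains the finitely many members of $P_\gamma$ that lie in no member of $P_{\gamma'}$. Add $w\setminus\mathrm{supp}(p)$ to the prescribed part, or append it as a new part. $\square$

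It follows that the supports of the conditions in a generic filter cover $X_t$, and that their levels are cofinal. Also, each block of a condition in the filter is contained in a part of some stronger condition in the filter.

**Large nodes.** If $t$ is large, $\mathbb T_t$ is the finite support product of $\omega$ copies of $Q_t$. The $j$th generic filter defines a continuous $g_j:X_t\to2$, taking the value $i$ on the part $a_i$ of each of its conditions. Put $\pi_t(x)=\langle g_j(x):j<\omega\rangle$. By genericity:

$(*)$ The function $g_j$ is constant on every block of every condition in the $j$th filter. Every member of $Q_t$ belongs to the $j$th filter for some $j$.

**Lemma 2.5.** *In this way a large node is correctly treated.*

*Proof:* For (a), take a condition in the $j$th filter with level above $\ell(s)$. By (b) and Lemma 2.2(1), all but finitely many members of $P_s$ lie in blocks of this condition. So $g_j$ is constant on them.

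For (d), let a condition and $\sigma\in2^n$ be given. Choose $x\in F$ outside the supports of its first $n$ coordinates. By Lemma 2.4, extend it to force $g_j(x)=\sigma(j)$ for all $j<n$. $\square$

The next lemma will let us treat every immediate successor of a large node.

**Lemma 2.6.** *Let $t=s^\frown r$ with $s$ large. There is a countable $\mathcal W\subseteq R_t$ with the following property. For every $b\in R_t$ and finite $u\subseteq E_s$, some $W\in\mathcal W$ contains $b$ and splits no member of $\bigcup_{\gamma\in u}P_\gamma$.*

*Proof:* Let $g_j$ be the coordinates of $\pi_s$. We first find $L\in R_s$ containing $\pi_s^{-1}\{r\}$. If this fibre is empty, take $L=\emptyset$. Otherwise choose $\gamma\in E_s$ and $L\in P_\gamma$ containing a point $x$ of the fibre. For any $x'\in X_s\setminus L$ there is a condition $(L,a;\gamma')\in Q_s$ with $x'\in a$. By $(*)$, $\pi_s(x')\ne\pi_s(x)$. So $L$ is as desired.

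Let $\mathcal W=\{L\cup\hat U:r\notin U\}$. This countable family is closed under finite unions and covers $X_t$. Hence every member of $R_t$ is contained in a member of $\mathcal W$.

We may assume $u\neq\emptyset$. Let $\gamma=\max u$. Enlarge $b$ to contain those members of the $P_{\gamma'}$, $\gamma'\in u$, which lie in no member of $P_\gamma$. It now suffices to avoid splitting members of $P_\gamma$. Put
$$J=\{j:g_j\text{ is constant on every member of }P_\gamma\}.$$
For distinct $K,K'\in P_\gamma$, applying $(*)$ to $(K,K';\gamma)$ gives $j\in J$ such that $g_j$ takes different values on $K$ and $K'$. So at most one $K^*\in P_\gamma$ satisfies $g_j\restriction K^*\equiv r(j)$ for all $j\in J$.

Choose $W_0\in\mathcal W$ containing $b$, and also $K^*$ if it exists. By Lemma 2.2(1), $W_0$ splits only finitely many members $K_1,\dots,K_n$ of $P_\gamma$, and none of them is $K^*$. For each $i$ choose $j_i\in J$ with $g_{j_i}\restriction K_i\equiv1-r(j_i)$. Let $U_i=\{y:y(j_i)\ne r(j_i)\}$. Then $\hat U_i$ contains $K_i$ and splits no member of $P_\gamma$. So $W=W_0\cup\hat U_1\cup\dots\cup\hat U_n$ is as required. $\square$

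**Small nodes.** If $t$ is small, put
$$\mathbb T_t=\mathbb S_t\times\mathrm{Fn}(\omega\times\omega,2).$$
The first factor adds the enumerated partition $P_t$, and is trivial if we define $P_t$ outright. The second adds Cohen reals $c^t_i$, $i<\omega$. We let $\pi_t$ take the value $c_i^t$ on $K_i^t$. There are four cases.

*Case 1: $t=s^\frown r$, with $s$ small or empty.* Let $U_n$ be the set of reals first differing from $r$ at $n$. Let $P_t$ consist of the sets $\hat U_n$, together with the member of $P_s$ on which $\pi_s$ has value $r$, if there is one. If $s$ is small, then $P_s\le P_t$.

*Case 2: $\ell(t)$ is a limit and $E_t$ is not cofinal in it.* Choose $\gamma_0<\gamma_1<\dots$ cofinal in $\ell(t)$, with each $t\restriction\gamma_n$ small, and with $\gamma_0=\max E_t$ if $E_t\ne\emptyset$. Choose nonempty sets $W_0\subsetneq W_1\subsetneq\dots$ such that $W_n$ is a finite union of members of $P_{\gamma_n}$. Require, for each $j\le n$, that $W_n$ contain the first $n$ members of $P_{\gamma_j}$ and all members of $P_{\gamma_j}$ lying in no member of $P_{\gamma_n}$.

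Let $P_t$ consist of $W_0$ and the sets $W_{n+1}\setminus W_n$. For $j\le n$, the set $W_n$ splits no member of $P_{\gamma_j}$. Hence $P_{\gamma_0}\le P_t$, and $P_{\gamma_j}\le^*P_t$ for all $j$.

*Case 3: $E_t$ is cofinal in $\ell(t)$.* Let $\mathbb S_t=S_t$, a countable poset, and let $\langle K^t_i:i<\omega\rangle$ be the generic sequence of parts. Each block of each condition in the filter lies in a member of $P_t$. So $P_\gamma\le^*P_t$ for cofinally many $\gamma\in E_t$.

*Case 4: $t=s^\frown r$, with $s$ large.* Take $\mathcal W$ from Lemma 2.6. A condition in $\mathbb S_t$ consists of a finite strictly increasing sequence of nonempty members of $\mathcal W$ and a finite $u\subseteq E_s$. An extension may enlarge $u$ and append sets which split no member of $\bigcup_{\gamma\in u}P_\gamma$, where $u$ is that of the weaker condition. Conditions with the same sequence form a centered set.

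By Lemma 2.6, the generic sequence $\langle W_n:n<\omega\rangle$ covers $X_t$. Define $P_t$ from it as in Case 2. For $\gamma\in E_s$, almost all $W_n$ split no member of $P_\gamma$, and each of the others splits only finitely many. So $P_\gamma\le^*P_t$.

**Lemma 2.7.** *In this way a small node is correctly treated, and $\mathbb T_t$ is $\sigma$-centered.*

*Proof:* In each case (b) follows from Lemma 2.2(2), and (a) follows from (b). Cases 2 and 3 ensure (c). For (d), an unbounded $F$ meets infinitely many $K_i^t$. The set of these $i$ belongs to the extension by $\mathbb S_t$, over which the reals $c^t_i$ are generic. Finally, both factors of $\mathbb T_t$ are $\sigma$-centered. $\square$

## 3. The chain condition

We prove by induction on $\alpha<\omega_2$ that $\mathbb T_\alpha\times\mathbb T_\alpha$ is ccc in $V[G_\alpha]$. Assume this below $\alpha$, so that $\mathbb P_\alpha$ is ccc. A standard argument first shows that large nodes are treated without delay.

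**Lemma 3.1.** *If $t$ is large and $st(t)=\alpha$, then $\alpha=\sup\{st(s):s\subsetneq t\}$. In particular $cf(\alpha)=\omega_1$.*

*Proof:* Let $\alpha'$ be this supremum. All proper initial segments of $t$ belong to $M=V[G_{\alpha'}]$, and it suffices to show $t\in M$. We show by induction on $\delta\in[\alpha',\alpha]$ that any large node in $V[G_\delta]$ whose proper initial segments lie in $M$ is itself in $M$. Let $\dot t$ name such a node, of length $\beta$.

Suppose $\delta=\zeta+1$ and $p\in\mathbb T_\zeta$ forces $\dot t\notin V[G_\zeta]$. Recursively choose increasing $\gamma_\xi<\beta$ and $p_\xi,p_\xi'\le p$, for $\xi<\omega_1$, which decide $\dot t\restriction\gamma_\xi$ in the same way and $\dot t\restriction\gamma_{\xi+1}$ in different ways. The pairs $(p_\xi,p_\xi')$ form an antichain in $\mathbb T_\zeta\times\mathbb T_\zeta$, a contradiction.

For limit $\delta$, work over $M$. If $cf(\delta)=\omega$, there is $\zeta<\delta$ such that conditions in $G_\zeta$ decide cofinally many initial segments of $\dot t$. So the node belongs to $V[G_\zeta]$.

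Finally let $cf(\delta)=\omega_1$, and suppose $p$ forces that $\dot t$ appears at no earlier stage. Choose $p_\xi\le p$, for $\xi<\omega_1$, deciding initial segments of increasing, cofinal lengths. Thin out so that for some $\zeta\in[\alpha',\delta)$ we have $p\in\mathbb P_\zeta$ and the supports of the $p_\xi$ are pairwise disjoint above $\zeta$. By the ccc, some generic $G_\zeta\ni p$ contains uncountably many $p_\xi\restriction\zeta$. The corresponding $p_\xi$ are pairwise compatible, and every further generic filter contains uncountably many of them. So $\dot t$ is forced to equal the union of the segments they decide. This union belongs to $V[G_\zeta]$, a contradiction. $\square$

Let $t$ be large and let $\delta<\ell(t)$ be a limit point of $E_t$. Then $s=t\restriction\delta$ falls under Case 3. By Lemma 2.2(3), the countable poset $Q_s$ consists precisely of the conditions in $Q_t$ of level below $\delta$. The following lemma is the heart of the proof.

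**Lemma 3.2.** *Let $t_0,\dots,t_{k-1}$ be large nodes of stage $\alpha$, and let $1\le n<\omega$. For $u<k$, let $\delta_u<\ell(t_u)$ be a limit point of $E_{t_u}$, and put $s_u=t_u\restriction\delta_u$. Suppose the $s_u$ are distinct and have the same stage $\zeta$. If $D\in V[G_\zeta]$ is dense open in $\prod_u(Q_{s_u})^n$, then every condition in $\prod_u(Q_{t_u})^n$ has an extension below a member of $D$.*

*Proof:* We first take $k=1$ and drop the index $u$. Write $K_i=K^s_i$ and $c_i=c_i^s$.

Call a condition in $(Q_t)^n$ *even* if its coordinates $(a_0^l,a_1^l;\gamma)$, $l<n$, have the same level and the same support. Even conditions are dense: use Lemma 2.4 to equalize the levels, and then add the missing members of the partition. The same holds in $(Q_s)^n$. We identify an even $q$ with the frame whose parts are
$$q(v)=\bigcap_{l<n}a^l_{v(l)},\qquad v\in2^n.$$
For even conditions, $q'\le q$ if and only if $q'$ coarsens $q$ and $q(v)\subseteq q'(v)$ for all $v$.

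*Step 1: preparing the given condition.* Let $q\in(Q_t)^n$. We may assume that $q$ is even, of level $\varepsilon>\delta$. By Lemma 2.2(4), $F_\delta$ meets infinitely many members of $P_\varepsilon$. By adding a new such member to each part, we may assume that each $q(v)$ meets $\{\delta\}\times2^\omega$.

Choose nonempty basic clopen sets $U_v$ with $t(\delta)\notin U_v$ and $\{\delta\}\times U_v\subseteq q(v)$. Form $\hat U_v$ at the node $s$. Then $\hat U_v\setminus q(v)$ belongs to $R_\delta$, so it meets only finitely many $K_i$. Using also (b) and Lemma 2.2(1), choose $m_0$ such that for all $i\ge m_0$:

(i) $K_i$ is contained in a block of $q$;

(ii) if $c_i\in U_v$, then $K_i\subseteq q(v)$.

The blocks of $q$ induce a finite partition $\mathcal E$ of $K_0\cup\dots\cup K_{m_0-1}$. By Lemma 2.2(3) and (c), $\mathcal E\subseteq\mathcal A_s$. Thus $\mathcal E$ and $\langle U_v:v\in2^n\rangle$ belong to $V[G_\zeta]$.

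*Step 2: a density argument in $V[G_\zeta]$.* Work in $\mathbb T_s$, below a member of the generic filter whose sequence of parts begins with $K_0,\dots,K_{m_0-1}$. A condition $p$ with parts $a_0,\dots,a_{m-1}$ is *neat* if its Cohen coordinate mentions only the $c_i$ with $i<m$. Neat conditions are dense. The *cells* of $p$ are the members of $\mathcal E$ and the $a_i$ with $m_0\le i<m$. A *labelling* of $p$ is a function $\lambda$ from its cells to $2^n$.

Say that $(p',d)$ *answers* $(p,\lambda)$ if $p'\le p$ is neat, $d\in D$ is even, and:

(α) $p'$ and $d$ have the same level and the same support;

(β) $e\subseteq d(\lambda(e))$ for every cell $e$ of $p$;

(γ) for every new part $a_i$ of $p'$ there is $v$ such that $a_i\subseteq d(v)$ and $p'\Vdash c_i\in U_v$.

Every pair $(p,\lambda)$ with $p$ neat has an answer. Indeed, let $d_0\in(Q_s)^n$ be the even condition with the level of $p$ such that $d_0(v)$ is the union of the cells labelled $v$. Choose an even $d\le d_0$ in $D$. Append to $p$ the nonempty sets $d(v)\setminus\mathrm{supp}(p)$ as new parts, and raise the level to that of $d$. Since $d\le d_0$, each block of $p$ outside its support lies in a new part or in a block of $d$ outside $\mathrm{supp}(d)$. So this is an extension in $S_s$. Since $p$ is neat, we can also force that the Cohen real of the new part $d(v)\setminus\mathrm{supp}(p)$ lies in $U_v$.

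Now suppose that $(p',d)$ answers $(p,\lambda)$, and let $\lambda'$ be another labelling of $p$. Extend $\lambda'$ to $p'$ by labelling each new part with its $v$ from (γ). Any answer for $p'$ and this extended labelling also answers $(p,\lambda')$. There are only finitely many labellings of $p$. Running through them, we obtain $p^*\le p$ such that every $(p,\lambda)$ has an answer $(p',d)$ with $p^*\le p'$.

By density, the generic filter on $\mathbb T_s$ contains such a $p^*$, for some neat $p$. Fix this $p$.

*Step 3: choosing the labelling.* Extend $q$ to an even $q'$ of level $\varepsilon$ by adding to one of its parts the members of $P_\varepsilon$ which meet $\mathrm{supp}(p)$ and lie outside $\mathrm{supp}(q)$. Each cell $e$ of $p$ lies in a block of $q$, and hence in a unique $q'(v)$. Put $\lambda(e)=v$. Let $(p',d)$ answer $(p,\lambda)$, with $p'$ in the generic filter.

By (α)–(γ), $d(v)$ is a union of cells labelled $v$ and of sets $K_i$ with $i\ge m_0$ and $c_i\in U_v$. So $d(v)\subseteq q'(v)$, by (ii). By (α), every other block of $d$ is a block of $p'$ outside its support. It therefore lies in some $K_i$ with $i\ge m_0$, and by (i) in a block of $q'$. Hence $q'\le d$.

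For general $k$, perform Step 1 at each $t_u$. Perform Step 2 in $\prod_u\mathbb T_{s_u}$, with $k$-tuples of labellings, choosing $d\in D$ below the $k$-tuple of conditions $d_0$. Since the $s_u$ are distinct nodes of stage $\zeta$, their filters form a generic filter on this product over $V[G_\zeta]$. Step 3 then applies in each coordinate. $\square$

**Lemma 3.3.** *$\mathbb T_\alpha\times\mathbb T_\alpha$ is ccc in $V[G_\alpha]$.*

*Proof:* A finite support product is ccc if all its finite subproducts are. By Lemma 2.7, it therefore suffices to show that
$$Q=\prod_{u<k}(Q_{t_u})^n$$
is ccc, where the $t_u$ are distinct large nodes of stage $\alpha$. No $t_u$ is an initial segment of another.

Let $\langle\delta^u_\xi:\xi<\omega_1\rangle$ enumerate $E_{t_u}$ increasingly, and put $s^u_\xi=t_u\restriction\delta^u_\xi$. Let $Q_\xi$ consist of the conditions whose levels at $t_u$ are below $\delta^u_\xi$, for every $u$. These countable posets form a continuous chain with union $Q$. For limit $\xi$ we have $Q_\xi=\prod_u(Q_{s_\xi^u})^n$.

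Let $A$ be a maximal antichain of $Q$. By Lemma 3.1, $cf(\alpha)=\omega_1$. So for each $\eta<\omega_1$, the pair
$$\bigl(\langle s^u_\eta:u<k\rangle,\ A\cap Q_\eta\bigr)$$
appears before stage $\alpha$. Choose a $\mathbb P_{\zeta(\eta)}$-name $h(\eta)$ for it, with $\zeta(\eta)<\alpha$. The function $h:\omega_1\to V$ belongs to $V[G_\alpha]$. Fix a name for $h$ and, in $V$, maximal antichains deciding its values. Each of these antichains is countable. So we may increase $\zeta(\eta)$ to ensure that the antichain for $h(\eta)$ lies in $\mathbb P_{\zeta(\eta)}$.

By Lemma 3.1 and the usual closure argument, there is a limit $\xi<\omega_1$ such that:

1. the nodes $s^u_\xi$, $u<k$, are distinct;
2. the ordinal $\zeta=\sup_{\eta<\xi}st(s^u_\eta)$ does not depend on $u$;
3. $\zeta(\eta)<\zeta$ for all $\eta<\xi$;
4. every member of $Q_\xi$ is compatible in $Q_\xi$ with a member of $A\cap Q_\xi$.

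By (3), $h\restriction\xi\in V[G_\zeta]$. Hence the nodes $s^u_\xi$ and the set $A\cap Q_\xi$ belong to $V[G_\zeta]$. By (2), each $s^u_\xi$ has stage exactly $\zeta$.

Apply Lemma 3.2 to the dense open set of members of $Q_\xi$ lying below a member of $A\cap Q_\xi$. It shows that $A\cap Q_\xi$ is predense in $Q$. So $A=A\cap Q_\xi$ is countable. $\square$

This completes the induction, and we obtain the main result.

**Theorem 3.4.** *Assume $\square_{\omega_1}$. The forcing $\mathbb P_{\omega_2}$ is ccc, and in its extension there is an infinite compact zero-dimensional Hausdorff space $Y$ with no nontrivial convergent sequence of length $\omega$ or $\omega_1$.*

*Proof:* The iteration is ccc by Lemma 3.3. Every node of the final model is coded by a subset of $\omega_1$, and so appears at an intermediate stage. By induction on its length, every node $t$ is treated, and $st(t)\ge\ell(t)$. We thus have a resolution system. Let $Y$ be its space.

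Suppose $\langle z_\xi:\xi<\kappa\rangle$ converges nontrivially to $x$, where $\kappa\in\{\omega,\omega_1\}$. By Lemma 1.2, each member of $R_x$ contains $e_x(z_\xi)$ for fewer than $\kappa$ indices $\xi$. Let $F=\{e_x(z_\xi):\xi<\kappa\}$. Choose a successor ordinal $\beta<\omega_2$ so large that $F\subseteq X_{x\restriction\beta}$ and $F\in V[G_\beta]$. Put $t=x\restriction\beta$.

If $\kappa=\omega_1$, some member of the countable partition $P_t$ contains $e_x(z_\xi)$ for uncountably many $\xi$. This is a contradiction.

If $\kappa=\omega$, then $F$ is unbounded in $X_t$. By (d), $\pi_t[F]$ is dense. Choose a nonempty $U$ with $x(\beta)\notin U$. The set $\hat U\in R_{x\restriction(\beta+1)}$ then contains infinitely many points of $F$, again a contradiction. $\square$

## 4. Cardinal functions

**Corollary 4.1.** *In the model of Theorem 3.4, let $B$ be the algebra of clopen subsets of $Y$.*

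*(i) Every nonprincipal ultrafilter on every homomorphic image of $B$ has character $\aleph_2$.*

*(ii) $alt(B)=pa(B)=\aleph_2$.*

*(iii) $B$ is atomless, has a countable dense subalgebra, and has countable tightness.*

*(iv) If $2^{\aleph_1}=\aleph_2$ holds in the ground model, then $|B|=2^{\aleph_0}=\aleph_2$.*

*Proof:* (i) Let $x$ be a nonisolated point of a closed set $H\subseteq Y$. Its character in $H$ is at most $|R_x|=\aleph_2$. Suppose it is $\kappa\le\aleph_1$, with base $\langle O_\xi:\xi<\kappa\rangle$. In a compact space character equals pseudocharacter, so we can choose $z_\xi\in\bigcap_{\eta\le\xi}O_\eta\setminus\{x\}$. This sequence converges to $x$, contrary to Theorem 3.4.

(ii) By (i), $pa(B)=\aleph_2$. A strictly increasing $\kappa$-sequence of filters whose union is an ultrafilter corresponds to a strictly decreasing sequence of closed sets whose intersection is a point. Choosing points from successive differences gives a nontrivial convergent $\kappa$-sequence. So $alt(B)\ge\aleph_2$.

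(iii) Consider a basic neighbourhood $Y\setminus e_x^{-1}[a]$. By Lemma 2.2(4), there is $y\ne x(0)$ with $(0,y)\notin a$. Choose $U\ni y$ such that $x(0)\notin U$ and $\{0\}\times U$ misses $a$. The neighbourhood then contains $\{z\in Y:z(0)\in U\}$. Hence the clopen sets depending on the first coordinate form a countable atomless dense subalgebra. Countable tightness follows from Theorem 3.4 and the Fact.

(iv) Each $\mathbb T_t$ has size at most $\aleph_1$. By induction, each $\mathbb P_\alpha$ has a dense subset of size at most $\aleph_2$ and preserves $2^{\aleph_1}=\aleph_2$. Hence there are $\aleph_2$ nodes in the final model, so $|B|\le\aleph_2$ and $2^{\aleph_0}\le\aleph_2$. The reverse inequalities follow from (i) and from $pa(B)\le2^{\aleph_0}$. $\square$

**Corollary 4.2.** *If ZFC is consistent, each of the following is independent of ZFC.*

*(1) Every infinite compact Hausdorff space contains a nontrivial convergent sequence of length $\omega$ or $\omega_1$.*

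*(2) Every infinite Boolean algebra has altitude at most $\aleph_1$.*

*(3) Every infinite Boolean algebra has pseudo-altitude at most $\aleph_1$.*

*(4) Every nonempty countably tight compact Hausdorff space has a point of character at most $\aleph_1$.*

*Proof:* Since $\square_{\omega_1}$ holds in $L$, Theorem 3.4 and Corollary 4.1 give a model in which all four fail.

Under CH, the closure of a countably infinite subset of a compact space has weight at most $\aleph_1$, which gives (1)–(3). Statement (4) also follows from CH, because every nonempty countably tight compact space has a point of character at most $2^{\aleph_0}$ (see [J]). $\square$
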